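\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}

\title[Limiting absorption and equivalence of spectral multipliers]
{$L^p$-limiting absorption principle and the equivalence of spectral multipliers of Schr\"odinger operators and the Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H=-\Delta+V$ on $\R^n$, $n\ge2$, where $V\in L^s$ is real and $\max\{\frac n2,\frac43\}<s<\frac{n+1}2$. Using the sharp local smoothing estimate for the free wave equation, we prove that $H$ and $-\Delta$ have the same $L^p$ spectral multipliers at positive energies, with comparable norms, for every $1<p<\infty$. For $n\ge3$ and $0\le V\in L^{n/2}$ this holds at all energies. In particular, $H$ satisfies the Bochner-Riesz conjecture. We also show that the wave operators are bounded on $L^p$ in an open range containing $[\frac{2n}{n+1},\frac{2n}{n-1}]$. The exponent $\frac{n+1}2$ is optimal: for each larger $s$, the Bochner-Riesz conjecture fails for some non-negative short range potential in $L^s$.
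\end{abstract}

\maketitle

\section{Introduction and main results}

This paper asks which functions of a Schr\"odinger operator $H=-\Delta+V$ are bounded on $L^p(\R^n)$ when only the integrability of $V$ is known. We begin with the resolvent estimates on which the subject rests. Write $R_0(z)=(-\Delta-z)^{-1}$ and $R_V(z)=(H-z)^{-1}$. By Kenig, Ruiz and Sogge \cite{KRS} and Guti\'errez \cite{Gu} (see \cite{KL} for a statement including $n=2$),
\begin{equation}\label{KRS}
\|R_0(z)\|_{L^p-L^r}\le C|z|^{\frac n2(\frac1p-\frac1r)-1}
\end{equation}
whenever $\frac2{n+1}\le\frac1p-\frac1r\le\frac2n$, $1<p<\frac{2n}{n+1}$ and $\frac{2n}{n-1}<r<\infty$. Goldberg and Schlag \cite{GS} obtained a perturbed version in dimension three. For real $V\in L^s$ with $\frac n2\le s\le\frac{n+1}2$ and $s>1$, the theorems of Ionescu and Schlag \cite{IS} and Koch and Tataru \cite{KT} give the \emph{$L^p$-limiting absorption principle}
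\begin{equation}\label{LAP}
\sup_{E\in I,\ 0<\epsilon<1}\|R_V(E\pm i\epsilon)\|_{L^{\frac{2(n+1)}{n+3}}-L^{\frac{2(n+1)}{n-1}}}<\infty
\end{equation}
on compact intervals $I\subset(0,\infty)$. They also show that the positive spectrum is absolutely continuous and that the wave operators $W_\pm=\lim_{t\to\pm\infty}e^{itH}e^{it\Delta}$ exist and are complete. For $s>\frac{n+1}2$ there may be positive eigenvalues \cite{IJ}.

Huang, Yao and Zheng \cite{HYZ} extended \eqref{LAP} down to zero energy. For $0\le V\in L^{n/2}\cap L^{n/2+\epsilon}$ they deduced a H\"ormander type multiplier theorem, and the uniform $L^p$ boundedness of the Bochner-Riesz means $S_E^\delta(H)=(1-H/E)_+^\delta$ for
\begin{equation}\label{BR}
\delta>\delta(p)=\max\Big\{n\Big|\frac1p-\frac12\Big|-\frac12,\ 0\Big\},
\end{equation}
provided that $|\frac1p-\frac12|\ge\frac1{n+1}$. Mizutani \cite{Mi} later proved the full analogue of \eqref{KRS} for scaling-critical potentials. The restriction on $p$, which also appears in \cite{COSY,SYY}, comes from the Stein-Tomas theorem.

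The usual way past this restriction is the intertwining property of $W_\pm$. The $L^p$ bounds of Yajima \cite{Y} and Beceanu \cite{B2} for $W_\pm$ require weighted decay of $V$, and for $n\ge4$ also smoothness. Indeed, Erdo\u{g}an, Goldberg and Green \cite{EGG}, building on Goldberg and Visan \cite{GV}, found continuous compactly supported potentials for which $W_\pm$ is unbounded on $L^p$ with $p>\frac{2n}{n-3}$. We show that the multipliers of $H$ are nevertheless those of $-\Delta$ for all $1<p<\infty$. We consider two classes of potentials:
\begin{itemize}
\item[(V1)] $n\ge2$, $V\in L^s(\R^n)$ is real, and $\max\{\frac n2,\frac43\}<s<\frac{n+1}2$;
\item[(V2)] $n\ge3$, $0\le V\in L^s(\R^n)$, and $s=\frac n2$.
\end{itemize}

Our proofs use the local smoothing estimate conjectured by Sogge \cite{So}. With $|D|=\sqrt{-\Delta}$, it reads
\begin{equation}\label{LS}
\|e^{it|D|}f\|_{L^q(\R^n\times[1,2])}\le C\|f\|_{W^{\alpha,q}},\qquad \tfrac{2n}{n-1}\le q<\infty,\quad \alpha>\delta(q).
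\end{equation}
For $n=2$ this is a theorem of Guth, Wang and Zhang \cite{GWZ}. OpenAI has recently given proofs for $n=3$ \cite{OAI} and for all $n$; the latter is presented by X.~Wang \cite{W}. We quote \eqref{LS} without proof. Since \cite{OAI,W} are preprints, we stress that for $n\ge3$ Theorems \ref{thm1} and \ref{thm2} depend on them, through \eqref{LS} only. Our main result is the following.

\begin{theorem}\label{thm1}
Let $1<p<\infty$ and let $F$ be a bounded Borel function on $\R$. Under {\rm(V2)},
\begin{equation}\label{main}
\|F(-\Delta)\|_{L^p-L^p}\le\|F(H)\|_{L^p-L^p}\le C\|F(-\Delta)\|_{L^p-L^p},
\end{equation}
with $C$ independent of $F$. Under {\rm(V1)}, the same holds for all $F$ supported in $[E_0,\infty)$, where $E_0>0$ is arbitrary and $C$ also depends on $E_0$.
\end{theorem}

No regularity is assumed of $F$, so every $L^p$ multiplier theorem for the Laplacian, endpoint cases included, passes to $H$. In particular, the results of \cite{HYZ} hold for all $1<p<\infty$, see Corollary \ref{cor}. For $p$ near $2$, Theorem \ref{thm1} follows from a bound for the wave operators. Put
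$$
a_s=\frac1{2n}\Big(\frac{n+1}s-1\Big),
$$
and note that $a_s>\frac1{2n}$ exactly when $s<\frac{n+1}2$.

\begin{theorem}\label{thm2}
Let $|\frac1p-\frac12|<a_s$. Under {\rm(V2)}, $W_\pm$ and $W_\pm^*$ are bounded on $L^p(\R^n)$. Under {\rm(V1)}, so are $W_\pm\Theta(-\Delta)$ and $\Theta(-\Delta)W_\pm^*$, for any smooth $\Theta$ which vanishes near $0$ and equals $1$ near infinity.
\end{theorem}

We do not claim that this range of $p$ is optimal, and the case $s=\frac{n+1}2$ is left open. For larger $s$ both theorems fail, even when the spectrum is purely absolutely continuous. Write $x=(x_1,x')\in\R\times\R^{n-1}$.

\begin{theorem}\label{thm3}
Let $n\ge2$, $0<a=|\frac1p-\frac12|<\frac1{n+1}$, $0<\theta\le1$ and $1<\beta<1+\theta(n-1)a$. There is a potential with $0\le V\le\jb{x}^{-\beta}$, supported in $\{x_1\ge1,\ |x'|\le x_1^{(1+\theta)/2}\}$, such that
$$
\sup_{1/2\le E\le2}\|S_E^\delta(H)\|_{L^p-L^p}=\infty\qquad\text{for}\quad 0<\delta<\delta_0=\frac{\theta(n-1)a-(\beta-1)}{1+\theta}.
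$$
\end{theorem}

These potentials lie in $L^s$ for $s\ge\frac{n+1}2+\frac{\theta(n-1)}2$. Taking $\theta$ small and $a\le\frac1{2n}$, so that $\delta(p)=0$, shows that the exponent $\frac{n+1}2$ cannot be raised. If instead $\theta=1$ and $\beta$ is close to $1$, then $\delta_0>\delta(p)$ for any given $0<a<\frac1{n+1}$. Thus for the short range potentials of Agmon \cite{A}, condition \eqref{BR} is insufficient at every $p\ne2$ outside the Stein-Tomas range.

Our approach is to sharpen the limiting absorption principle for $p$ slightly below $\frac{2n}{n+1}$. We prove that the Fourier transform in $\lambda$ of $(I+VR_0(\lambda^2\pm i0))^{-1}$ lies in $L^p$ with the weight $\jb{t}^{(n-1)(1/p-1/2)}$. This weight defines a convolution algebra precisely when $p<\frac{2n}{n+1}$, and it matches the growth in time allowed by \eqref{LS}. The use of a Wiener lemma for operator families that are integrable only in the strong sense is due to Beceanu \cite{B1} and Beceanu and Goldberg \cite{BG}, in dimension three. To remove the loss in \eqref{LS} we adapt the sparse covering argument of Tao \cite{T}.

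Section \ref{sec2} contains the proofs of Theorems \ref{thm1} and \ref{thm2} and their applications, and Section \ref{sec3} the proof of Theorem \ref{thm3}. We write $A\lesssim B$ for $A\le CB$, and put $\jb{t}=(1+|t|^2)^{1/2}$ and $t_\pm=\max\{\pm t,0\}$. The letter $M$ denotes an arbitrarily large integer and $\epsilon$ an arbitrarily small positive number; constants may depend on both.

\section{Wave operators and spectral multiplier estimates}\label{sec2}

\subsection{Space-time estimates for free waves.}
For $1\le p\le2$ we set
$$
q=p',\quad a=\frac1p-\frac12,\quad \sigma=(n-1)a,\quad \gamma=\frac{1+2na}{n+1},\quad \|u\|_{X^r}=\|\jb{t}^\sigma u\|_{L^r_xL^p_t}.
$$
In mixed norms the time norm is always taken first. We call $p$ \emph{admissible} if $\frac1{2n}<a<a_s$. In that case
\begin{equation}\label{adm}
0<\sigma-\frac1q<1,\qquad \gamma<\frac1s<\frac1p,\qquad a<\frac1s-\frac1{2n}.
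\end{equation}
Let $R_0^\pm(\lambda)=R_0(\lambda^2\pm i0)$, and let $\mathcal E(\lambda)=\frac\lambda{\pi i}(R_0^+(\lambda)-R_0^-(\lambda))$ be the spectral density of $|D|$. For a function $T$ of $\lambda$ put $\check T(t)=\frac1{2\pi}\int e^{-it\lambda}T(\lambda)\,d\lambda$. Given any real $\chi\in C_0^\infty(0,\infty)$, we denote by $\tilde\chi$ another such function, equal to $1$ near the support of $\chi$, and define
$$
U(t)=\chi(|D|)e^{-it|D|}=2\pi(\chi\mathcal E)^\vee(t),\qquad \Gamma(t)=(\chi R_0^+)^\vee(t).
$$
By the asymptotics of the Fourier transform of the measure on the sphere, the kernel $K_t$ of $U(t)$ satisfies
\begin{gather}
|K_t(x)|+|\nabla K_t(x)|\lesssim\jb{t}^{-\frac{n-1}2}\jb{|t|-|x|}^{-M},\label{ker}\\
K_t(x)=|x|^{-\frac{n-1}2}k(|x|-t)+O(|x|^{-\frac{n+1}2}),\qquad t>0,\ |x|\ge1,\label{asy}
\end{gather}
where $k$ is a Schwartz function. Moreover $\Gamma(t)=m_t(|D|)$ with
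\begin{equation}\label{mt}
m_t(\mu)=\frac i{2\mu}\chi(\mu)e^{-it\mu}\mathbf 1_{t>0}+e_t(\mu),
\end{equation}
where $e_t(|\xi|)$ is a symbol of order $-2$ whose seminorms are $O(\jb{t}^{-M})$. For $\mu$ away from the support of $\chi$, this follows by integrating by parts in $\lambda$. For the other $\mu$, it follows from the formula
$$
m_t(\mu)=ie^{-it\mu}\int_{-\infty}^te^{i\tau\mu}\Big(\frac{\chi}{\mu+\cdot}\Big)^\vee(\tau)\,d\tau .
$$
Consequently the kernel of $e_t(|D|)$ is bounded by
\begin{equation}\label{et}
C\jb{t}^{-M}\jb{x}^{-M}|x|^{2-n},
\end{equation}
with $1+|\log|x||$ in place of $|x|^{2-n}$ when $n=2$.

\begin{lemma}\label{lem1}
If $1\le p\le2$ and $\frac1p-\frac1r\ge\gamma$, then $\|U(t)f\|_{X^r}\lesssim\|f\|_p$. If $p$ is admissible and $\gamma\le\frac1p-\frac1r\le\frac1s$, the same holds with $(\chi R_0^\pm)^\vee(t)$ in place of $U(t)$.
\end{lemma}

\begin{proof}
For $p=2$ and $r\ge\frac{2(n+1)}{n-1}$, the first claim follows from Plancherel's theorem in $t$, Minkowski's inequality and the Stein-Tomas theorem. For $p=1$ and $r=\infty$ it follows from \eqref{ker}. Complex interpolation gives the range $\frac1r\le\frac{n-1}{(n+1)q}$, which is the stated one. The second claim follows from \eqref{mt}, \eqref{et}, the inequalities of Young and Hardy-Littlewood-Sobolev, and complex conjugation.
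\end{proof}

The next estimate has no loss in time. With $\tilde q=q$ it would be the endpoint inequality which Heo, Nazarov and Seeger \cite{HNS} proved for $n\ge4$ and $q>\frac{2(n-1)}{n-3}$.

\begin{proposition}\label{prop1}
Let $\frac{2n}{n-1}\le q<\tilde q\le\infty$. Then
\begin{equation}\label{LSU}
\|\jb{t}^{-\sigma}U(t)g\|_{L^{\tilde q}_xL^q_t}\lesssim\|g\|_q .
\end{equation}
If in addition $\frac1q-\frac1{\tilde q}<\frac2n$, then with $\tilde p=\tilde q'$,
\begin{equation}\label{LSG}
\|\jb{t_+}^{-\sigma}\Gamma(t)g\|_{L^{\tilde q}_xL^q_t}\lesssim\|g\|_q,\qquad
\Big\|\int\Gamma(t)G(t)\,dt\Big\|_p\lesssim\|\jb{t_+}^\sigma G\|_{L^{\tilde p}_xL^p_t}.
\end{equation}
\end{proposition}

\begin{proof}
The two estimates in \eqref{LSG} are dual, and the first follows from \eqref{LSU}, \eqref{mt} and \eqref{et}. To prove \eqref{LSU}, put $\N g(x)=\|\jb{t}^{-\sigma}U(t)g(x)\|_{L^q_t}$. H\"older's inequality and \eqref{ker} give
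\begin{equation}\label{triv}
\jb{t}^{-\sigma q}\big(|U(t)g(y)|+|\nabla U(t)g(y)|\big)^q\lesssim\int\jb{|t|-|x-y|}^{-M}|g(x)|^q\,dx .
\end{equation}
In particular $\|\N g\|_\infty\lesssim\|g\|_q$. We shall show that every finite $1$-separated set $Y\subset\R^n$ satisfies
\begin{equation}\label{Y}
\sum_{y\in Y}\N g(y)^q\lesssim(\#Y)^\epsilon\|g\|_q^q .
\end{equation}
For $\|g\|_q=1$ this yields $|\{\N g>\beta\}|\lesssim\beta^{-q/(1-\epsilon)}$, and \eqref{LSU} follows.

{\bf Step 1 (One ball).} Let $Y\subset B(0,L)$ with $L\ge10$. We claim that the left side of \eqref{Y} is $O(L^\epsilon\|g\|_q^q)$. By conjugation we need only consider $t>0$. Put $T_0=L^{n+3}$. The function $U(t)g$ has bounded Fourier support, so its $\ell^q(Y)$ norm is controlled by its $L^q$ norm. Since $\sigma=\delta(q)+\frac1q$, rescaling \eqref{LS} to each dyadic time interval gives
\begin{equation}\label{short}
\sum_{y\in Y}\int_0^{2T_0}\jb{t}^{-\sigma q}|U(t)g(y)|^q\,dt\lesssim L^\epsilon\|g\|_q^q .
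\end{equation}
For $T\ge T_0$ let $A_T=\{x:||x|-T|\le3L\}$. Let $c(T)$ be the norm of the map $g\mapsto T^{-\sigma}U(T+\tau)g(y)$ from $L^q(A_T)$ to $L^q(Y\times[0,L])$. For $g$ supported in $A_T$, write $x=(T+\rho)\omega$ with $|\rho|\le3L$ and $\omega\in S^{n-1}$, and put $h(\rho,\omega)=T^{\frac{n-1}q}g(x)$. Then $\|h\|_{L^q(d\rho d\omega)}\approx\|g\|_q$. As $|x-y|=T+\rho-y\cdot\omega+O(L^2/T)$, formula \eqref{asy} gives
$$
T^{-\sigma}U(T+\tau)g(y)=\iint\big[k(\rho-y\cdot\omega-\tau)+O(L^2/T)\big]h(\rho,\omega)\,d\rho\,d\omega .
$$
The error term has operator norm $O(L^{n+3}/T)=O(1)$, and the main term does not depend on $T$. Hence $c(T)\lesssim1+c(T_0)\lesssim L^\epsilon$ by \eqref{short}.

We apply this to $g\mathbf 1_{A_T}$ on the time interval $[T,T+L]$, for $T=T_0,T_0+L,\dots$, and sum using the bounded overlap of the annuli. If $t\in[T,T+L]$, $y\in Y$ and $x\notin A_T$, then $|t-|x-y||\ge L$. So by \eqref{triv} the remaining parts of $g$ contribute $O(L^{-M}\|g\|_q^q)$ in total, and the claim follows.

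{\bf Step 2 (Sparse families of balls).} There is $A=A(n)\ge2$ such that the same bound holds when $Y$ is covered by at most $L$ balls $B(z_i,L)$ with $L^A$-separated centers.

To see this, let $\nu$ be a smooth probability density on $SO(n)$, supported within distance $L^{-n-2}$ of the identity, each of whose derivatives is bounded by a power of $L$. Put
$$
P_ig(x)=\int g(z_i+O(x-z_i))\,\nu(O)\,dO,\qquad g_i=P_i\tilde\chi(|D|)g .
$$
Then $U(t)g_i=P_iU(t)g$. The gradient bound in \eqref{triv} therefore gives
$$
\N g(y)\le\N g_i(y)+CL^{-n-1}\|g\|_q,\qquad y\in B(z_i,L).
$$
Since $\#Y\lesssim L^{n+1}$, Step 1 reduces matters to the inequality $\sum_i\|g_i\|_q^q\lesssim\|g\|_q^q$. Its analogue for $q=\infty$ is trivial, so by interpolation we may take $q=2$.

On the Fourier side, $P_i=e^{-iz_i\cdot\xi}Pe^{iz_i\cdot\xi}$. Here $P$ acts on each sphere $|\xi|=\lambda$ through a smooth kernel $\kappa(\omega,\omega')$, each of whose derivatives is bounded by a power of $L$. For $\lambda$ in the support of $\tilde\chi$ and $i\neq l$, stationary phase gives
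$$
\Big|\int\kappa(\omega,\omega'')e^{i\lambda(z_i-z_l)\cdot\omega''}\kappa(\omega',\omega'')\,d\omega''\Big|\lesssim L^{C(n)}|z_i-z_l|^{-\frac{n-1}2}\le L^{-1}
$$
if $A$ is large. Thus the operator matrix $(P_i\tilde\chi(|D|)^2P_l^*)_{i,l}$ has bounded diagonal entries, off-diagonal entries of norm $O(L^{-1})$, and at most $L$ rows. It is therefore bounded on $\ell^2(L^2)$, which is the case $q=2$.

{\bf Step 3 (General sets).} Here we follow \cite{T}. We may assume $N=\#Y\ge10$. Fix an integer $K$ and put $L_0=N$, $L_{l+1}=2(2L_l)^A$. For $y\in Y$ let $l(y)$ be the least $l\ge0$ such that $\#(Y\cap B(y,L_{l+1}))\le N^{(l+1)/K}$. Then $l(y)<K$, and $\#(Y\cap B(y,L_l))\ge N^{l/K}$ for $l=l(y)$.

Let $Z$ be a maximal subset of $\{y:l(y)=l\}$ with mutual distances greater than $2L_l$. By the two counting bounds, at most $N^{1/K}$ points of $Z$ lie within $L_{l+1}/2$ of a given one. So $Z$ splits greedily into at most $N^{1/K}$ sets which are $(2L_l)^A$-separated. Applying Step 2 to each of them with $L=2L_l\le N^{C_K}$, we bound the left side of \eqref{Y} by $C_\epsilon KN^{1/K+\epsilon C_K}\|g\|_q^q$. Choosing first $K$ large and then $\epsilon$ small proves \eqref{Y}.
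\end{proof}

\subsection{A weighted $L^p$-limiting absorption principle.}
For the rest of this section we assume (V1) or (V2).

\begin{lemma}\label{lem2}
Let $p$ be admissible. Then $I+VR_0^\pm(\lambda)$ is invertible on $L^p$ for $\lambda>0$, and its inverse is the norm limit of $I-VR_V(\lambda^2\pm i\epsilon)$ as $\epsilon\to0$, locally uniformly in $\lambda$. The inverse is uniformly bounded for $\lambda>0$ under {\rm(V2)}, and for $\lambda\ge\lambda_0>0$ under {\rm(V1)}.
\end{lemma}

\begin{proof}
Put $K(z)=VR_0(z)$. This operator is bounded on $L^p$ by \eqref{KRS} and \eqref{adm}. It is also norm continuous up to either side of $(0,\infty)$. Indeed, by \eqref{KRS} we may take $V$ bounded with compact support. Then dominated convergence applies, because the kernel of $R_0(z)$ is $O(|x|^{-(n-1)/2})$ at infinity and $q>\frac{2n}{n-1}$. By the resolvent identity, it remains to bound $VR_V(z)$ on $L^p$ for $z=\lambda^2\pm i\epsilon$.

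Under (V2), Mizutani \cite{Mi} proved that $R_V(z)$ satisfies \eqref{KRS} for all $z\notin[0,\infty)$, which is enough.

Assume (V1). By \eqref{KRS}, $K(z)$ maps $L^{p_1}$ to $L^{p_2}$ whenever
$$
\frac1{p_i}-\frac12\in\Big(\frac1{2n},\frac1s-\frac1{2n}\Big),\qquad
\Big|\frac1{p_1}-\frac1{p_2}\Big|\le\min\Big\{\frac2n-\frac1s,\ \frac1s-\frac2{n+1}\Big\}.
$$
By \eqref{LAP}, $VR_V(z)$ maps $L^{p_1}$ to $L^{p_2}$ when $\frac1{p_1}-\frac12=\frac1{n+1}$ and $\frac1{p_2}-\frac12=\frac1s-\frac1{n+1}$. Both numbers lie in the above interval, and so does $a$. For large $l$, the identity
$$
VR_V(z)=-\sum_{i=1}^{2l}(-K(z))^i+K(z)^l\,VR_V(z)\,K(z)^l
$$
therefore gives the bound for $\lambda$ in compact subsets of $(0,\infty)$. For large $\lambda$ we use the Neumann series, since $\|K(z)\|_{L^p-L^p}\lesssim\lambda^{n/s-2}$.
\end{proof}

We write $R_V^\pm=R_0^\pm(I+VR_0^\pm)^{-1}$ for the boundary values of $R_V$. Let $J=\mathbb Z$ under (V2), and let $J=\{j\ge j_0\}$ with any fixed integer $j_0$ under (V1). Put $V_j(x)=4^{-j}V(2^{-j}x)$. We say that an estimate holds \emph{at unit scale} if it holds with $V_j$ in place of $V$, uniformly in $j\in J$. For example, $\|V\|_s\lesssim1$ at unit scale. The same is true of the bound for $(I+VR_0^\pm(\lambda))^{-1}$ when $\lambda$ lies in a compact subset of $(0,\infty)$.

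\begin{proposition}\label{prop2}
Let $p$ be admissible and $\gamma\le\frac1p-\frac1r\le\frac1s$. If $T=\chi R_V^\pm$ or $T=\chi(I-R_V^\pm V)\mathcal E$, then $\|\check T(t)f\|_{X^r}\lesssim\|f\|_p$ at unit scale.
\end{proposition}

\begin{proof}
Let $\A$ be the space of compactly supported, norm continuous functions $T:\R\to\mathcal B(L^p)$ with $\|T\|_\A=\|\check T\|_{L^p-X^p}<\infty$. Since $\sigma q>1$, we have $X^p\subset L^1(\R;L^p)$. Thus $T(\lambda)f=\int e^{it\lambda}\check T(t)f\,dt$ and $\sup_\lambda\|T(\lambda)\|\lesssim\|T\|_\A$. In particular, the elements of $\A$ supported in a fixed compact set form a Banach space.

{\bf Step 1 (Products).} We claim that for $r\ge p$,
\begin{equation}\label{prod}
\|(T_1T_2)^\vee\|_{L^p-X^r}\lesssim\|\check T_1\|_{L^p-X^r}\|T_2\|_\A .
\end{equation}
Put $G(\tau)=\check T_2(\tau)f$ and $b(x,t,\tau)=|\check T_1(t)G(\tau)(x)|$. The function $\jb{t}^\sigma|(T_1T_2)^\vee(t)f(x)|$ is at most a constant times
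$$
\int\jb{t-\tau}^\sigma b(x,t-\tau,\tau)\,d\tau+\int\jb{\tau}^\sigma b(x,t-\tau,\tau)\,d\tau .
$$
By Minkowski's inequality, the $L^r_xL^p_t$ norm of the first term is at most $\|\check T_1\|\int\|G(\tau)\|_p\,d\tau\lesssim\|\check T_1\|\|G\|_{X^p}$. By H\"older's inequality and $\sigma q>1$, the $p$-th power of the $L^p_t$ norm of the second term is at most
$$
C\iint\jb{\tau}^{\sigma p}\jb{t}^{\sigma p}b(x,t,\tau)^p\,dt\,d\tau .
$$
Taking the $L^{r/p}_x$ norm inside the $\tau$-integral gives $C\|\check T_1\|^p\|G\|_{X^p}^p$. This proves \eqref{prod}. The case $r=p$ shows that $\A$ is an algebra.

{\bf Step 2 (Inversion).} By Lemma \ref{lem1} and H\"older's inequality, $K=\tilde\chi VR_0^\pm$ satisfies $\|K\|_\A\lesssim1$. Fix $\psi\in C_0^\infty(\R)$ equal to $1$ on $[-1,1]$. For $\lambda_0$ in the support of $\chi$ and small $d>0$, put
$$
T_d(\lambda)=\psi(\lambda)\big(K(\lambda_0+d\lambda)-K(\lambda_0)\big).
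$$
Let $\|f\|_p=1$ and $h(\tau)=\|\check K(\tau)f\|_p$, so that $\|\jb{\tau}^\sigma h\|_p\lesssim1$. Then
$$
\|\check T_d(t)f\|_p\le\int|\check\psi(t-d\tau)-\check\psi(t)|\,h(\tau)\,d\tau .
$$
We estimate this function of $t$ in the norm $\|\jb{t}^\sigma\cdot\|_p$. The region $|\tau|\le1/d$ contributes at most $C\int_{|\tau|\le1/d}d|\tau|h(\tau)\,d\tau\lesssim d^{\sigma-1/q}$. In the region $|\tau|>1/d$, the term $\check\psi(t)$ contributes at most $C\int_{|\tau|>1/d}h\lesssim d^{\sigma-1/q}$. The remaining term is the convolution of $|\check\psi|$ with $d^{-1}h(t/d)\mathbf 1_{|t|>1}$, and the weighted norm of the latter function is $O(d^{\sigma-1/q})$. Hence $\|T_d\|_\A\lesssim d^{\sigma-1/q}$.

Let $B=(I+K(\lambda_0))^{-1}$, which is uniformly bounded by Lemma \ref{lem2}. For $\phi\in C_0^\infty(-1,1)$ we have
$$
\phi(\lambda)\big(I+K(\lambda_0+d\lambda)\big)^{-1}=\phi(\lambda)\sum_{l\ge0}(-BT_d(\lambda))^lB .
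$$
By Step 1 the series converges in $\A$ for some $d$ independent of $\lambda_0$ and $j$. Undoing the change of variables and using a finite partition of unity, we obtain $\|\chi(I+VR_0^\pm)^{-1}\|_\A\lesssim1$.

{\bf Step 3 (Conclusion).} Write $\chi R_V^\pm=\tilde\chi R_0^\pm\cdot\chi(I+VR_0^\pm)^{-1}$ and $\chi R_V^\pm V\mathcal E=\chi R_V^\pm\cdot\tilde\chi V\mathcal E$. Now apply \eqref{prod} and Lemma \ref{lem1}, which also gives $\|\tilde\chi V\mathcal E\|_\A\lesssim1$.
\end{proof}

We also need two standard facts about smooth functions of $H$. For $\Phi$ supported in $(0,\infty)$, the operator $\Phi(\sqrt H)$ is understood to vanish on the non-positive spectrum. The heat kernel of $H+C$ satisfies a Gaussian upper bound, with $C=0$ under (V2) and with $C$ large under (V1); see \cite{Si}. Hence by \cite[Lemma 4.3]{DOS}, at unit scale and for $\Phi$ supported in $[\frac14,4]$,
\begin{equation}\label{smooth}
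|\Phi(\sqrt H)(x,y)|\lesssim\|\Phi\|_{C^{M+1}}\jb{x-y}^{-M}.
\end{equation}
Also, Mikhlin multipliers of $H+C$ are bounded on $L^p$ for $1<p<\infty$ \cite[Theorem 3.1]{DOS}.

From now on $\chi$ is supported in $[\frac14,4]$ and equals $1$ on $[\frac12,2]$. We fix a real $\eta\in C_0^\infty(\frac12,2)$ with $\sum_{j\in\mathbb Z}\eta(2^{-j}\lambda)=1$ for $\lambda>0$, and put
$$
Q_j=\chi(2^{-j}\sqrt H),\qquad Q_j^0=\chi(2^{-j}|D|),\qquad \Pi_j=\eta(2^{-j}|D|).
$$
The finite sums $\sum\pm Q_j$ over subsets of $J$ are uniformly bounded on $L^p$, $1<p<\infty$. For $1<p\le2$, Khintchine's inequality and duality therefore give
\begin{equation}\label{LP}
\sum_{j\in J}\|Q_jf\|_p^2\lesssim\|f\|_p^2,\quad
\sum_{j\in J}\|Q_jg\|_q^q\lesssim\|g\|_q^q,\quad
\Big\|\sum_{j\in J}Q_jh_j\Big\|_p^p\lesssim\sum_{j\in J}\|h_j\|_p^p .
\end{equation}
The same holds for $Q_j^0$ and $\Pi_j$. Below, all sums over $j$ may be taken finite, since the bounds are uniform and the full sums converge strongly in $L^2$.

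\subsection{$L^p$ boundedness of the wave operators.}\mbox{}

{\bf Proof of Theorem \ref{thm2}.} The operators $W_+$ and $W_-$ are complex conjugates of each other. By duality, interpolation and Mikhlin's theorem, it suffices to bound $W_+\sum_{j\in J}\Pi_j$ on $L^p$ and on $L^q$ for each admissible $p$.

{\bf Step 1 (Unit scale).} Let $f,g$ be Schwartz functions. Writing $W_+$ as an Abel limit and using Lemma \ref{lem2}, we have the usual stationary formula
\begin{align}
\jb{(I-W_+)\Pi_0f,g}&=\int\eta(\lambda)\jb{\mathcal E(\lambda)f,VR_V^+(\lambda)g}\,d\lambda\label{st1}\\
&=\int\eta(\lambda)\jb{(I-R_V^-(\lambda)V)\mathcal E(\lambda)f,VR_0^+(\lambda)g}\,d\lambda .\label{st2}
\end{align}
The second line follows from the resolvent identity. To bound \eqref{st1} by $\|f\|_q\|g\|_p$, we take $u=(\chi R_V^+)^\vee g$ and $v=(\eta\mathcal E)^\vee f$. To bound \eqref{st2} by $\|f\|_p\|g\|_q$, we take $u=(\eta(I-R_V^-V)\mathcal E)^\vee f$ and $v=\Gamma(t)g$. In both cases, Plancherel's theorem in $\lambda$ bounds the integral by $2\pi\iint|V||u||v|\,dx\,dt$.

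For any function $V'$ of $x$, H\"older's inequality gives
$$
\iint|V'||u||v|\le\|V'\|_{\tilde s}\|u\|_{X^r}\|\jb{t}^{-\sigma}v\|_{L^{\tilde q}_xL^q_t},\qquad
\frac1{\tilde s}=\Big(\frac1p-\frac1r\Big)+\Big(\frac1q-\frac1{\tilde q}\Big).
$$
Propositions \ref{prop2} and \ref{prop1} control the last two norms when the first bracket lies in $[\gamma,\frac1s]$ and the second is small and positive. Since $\gamma<\frac1s$, this allows every $\tilde s$ in a neighborhood of $s$. Define $s_\pm$ by $\frac n{s_\pm}=\frac ns\mp\kappa$ with $\kappa>0$ small. After rescaling, we conclude that
$$
\|(W_+-I)\Pi_j\|_{L^p-L^p}+\|(W_+-I)\Pi_j\|_{L^q-L^q}\lesssim v_j:=\|V_j\|_{L^{s_-}+L^{s_+}},\qquad j\in J.
$$

{\bf Step 2 (Summation).} Under (V1), $v_j\lesssim2^{j(n/s-2)}\|V\|_s$ decays geometrically. Under (V2),
$$
v_j=\inf_{V=V'+V''}\big(2^{j\kappa}\|V'\|_{s_-}+2^{-j\kappa}\|V''\|_{s_+}\big),
$$
so $(v_j)\in\ell^{n/2}$, because $(L^{s_-},L^{s_+})_{1/2,\,n/2}=L^{n/2}$. As $a<\frac2n$, in both cases $(v_j)\in\ell^{1/a}(J)$. By the intertwining property,
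$$
W_+\sum_j\Pi_j=\sum_jQ_j\Pi_j+\sum_jQ_j(W_+-I)\Pi_jQ_j^0 .
$$
The first sum is the expectation of $(\sum\varepsilon_jQ_j)(\sum\varepsilon_j\Pi_j)$ over random signs $\varepsilon_j$, so it is bounded on $L^p$ and $L^q$. The bilinear form of the second is at most $C\sum v_j\|Q_j^0f\|_p\|Q_jg\|_q$, and the same holds with $p$ and $q$ exchanged. Since $a+\frac12+\frac1q=1$, H\"older's inequality and \eqref{LP} finish the proof. $\hfill\Box$

\subsection{Equivalence of spectral multipliers.}\mbox{}

{\bf Proof of Theorem \ref{thm1}.}

{\bf Step 1 (The lower bound).} This is a transplantation argument in the spirit of \cite{KST}. Let $f\in C_0^\infty$ and $f_y=f(\cdot-y)$. Let $\nu_y$ be the spectral measure of $H$ for $f_y$, and $\nu$ that of $-\Delta$ for $f$. For non-real $z$,
$$
|\jb{(R_V(z)-R_0(z))f_y,f_y}|\le C\||V|^{1/2}R_0(z)f_y\|_2\to0\qquad(|y|\to\infty).
$$
These measures have the same mass, so $\nu_y\to\nu$ weakly. By \eqref{LAP}, the $\nu_y$ have uniformly bounded densities on each compact subset of $(0,\infty)$. Since $\nu$ is carried by $(0,\infty)$, it follows that $\int F\,d\nu_y\to\int F\,d\nu$ for every bounded Borel $F$. By polarization $\jb{F(H)f_y,g_y}\to\jb{F(-\Delta)f,g}$, which gives the first inequality in \eqref{main}.

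{\bf Step 2 (Reduction to a bilinear operator).} Fix an admissible exponent $p_0$, with associated $q_0$ and $\sigma_0$. For $p_0\le p\le q_0$ the upper bound follows from Theorem \ref{thm2} and the identity $F(H)=W_+F(-\Delta)W_+^*$. By duality it remains to treat $1<p<p_0$. We change notation and regard $F$ as a function of $\sqrt H$.

We first work at unit scale, with $F$ supported in $[\frac12,2]$. Stone's formula gives
\begin{equation}\label{stone}
F(\sqrt H)-F(|D|)=-\frac1{\pi i}\int\lambda F(\lambda)\big(R_0^+VR_V^+-R_0^-VR_V^-\big)(\lambda)\,d\lambda .
\end{equation}
Complex conjugation exchanges the two terms, so we consider only the first. Write $\lambda F(\lambda)=\int\varphi(t)e^{-it\lambda}dt$. Applied to $\chi(\sqrt H)h$, this term is a constant multiple of
$$
\mathcal T(\varphi,h)=\int\varphi(t)\,(\Gamma*G)(t)\,dt,\qquad G=Vu,\qquad u(\tau)=(\chi R_V^+)^\vee(\tau)\chi(\sqrt H)h,
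$$
where $*$ is convolution in time. We regard $\mathcal T$ as a bilinear operator in arbitrary $\varphi$ and $h$. By the spectral theorem $u(\tau)=(m_\tau\chi)(\sqrt H)h$, and \eqref{mt}, \eqref{smooth} give
\begin{equation}\label{causal}
|(m_\tau\chi)(\sqrt H)(x,y)|\lesssim\jb{x-y}^{-M}\times
\begin{cases}\jb{\tau}^{M+1},&\tau\ge0,\\ \jb{\tau}^{-M},&\tau<0.\end{cases}
\end{equation}
Fix $\tilde p$ slightly smaller than $p_0$. If $p_1$ is close enough to $p_0$, then Proposition \ref{prop2} applies to $p_1$ with $\frac1r=\frac1{\tilde p}-\frac1s$. With $\sigma_1=(n-1)(\frac1{p_1}-\frac12)$ it yields
\begin{equation}\label{G}
\|\jb{\tau}^{\sigma_1}G\|_{L^{\tilde p}_xL^{p_1}_\tau}\lesssim\|h\|_{p_1}.
\end{equation}

{\bf Step 3 (The case $p=p_0$).} We claim that for all $p_1$ in a neighborhood of $p_0$,
\begin{equation}\label{T0}
\|\mathcal T(\varphi,h)\|_{p_0}\lesssim\|\jb{t}^{\sigma_0}\varphi\|_{p_0}\|h\|_{p_1}.
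\end{equation}
We use \eqref{G} and H\"older's inequality for $\tau\ge0$, and \eqref{causal} for $\tau<0$, to get $\|\jb{\tau_-}^{\sigma_0}G\|_{L^{\tilde p}_xL^1_\tau}\lesssim\|h\|_{p_1}$. Now
$$
\mathcal T(\varphi,h)=\int\Gamma(t)\widetilde G(t)\,dt,\qquad \widetilde G(t)=\int\varphi(t+\tau)G(\tau)\,d\tau .
$$
Since $\jb{t_+}\lesssim\jb{t+\tau}\jb{\tau_-}$, Young's inequality in time bounds $\|\jb{t_+}^{\sigma_0}\widetilde G\|_{L^{\tilde p}_xL^{p_0}_t}$ by the right side of \eqref{T0}. The claim follows from \eqref{LSG}.

{\bf Step 4 (The case $p=1$).} We claim that $\|(\Gamma*G)(t)\|_1\lesssim\jb{t}^{\frac{n-1}2}\|h\|_1$, and hence
\begin{equation}\label{T1}
\|\mathcal T(\varphi,h)\|_1\lesssim\|\jb{t}^{\frac{n-1}2}\varphi\|_1\|h\|_1 .
\end{equation}
It suffices to take for $h$ the unit mass at a point $y$. Then $\chi(\sqrt H)h$ is bounded in $L^{p_0}\cap L^2$ by \eqref{smooth}, so the left side of \eqref{G} with $p_1=p_0$ is $O(1)$. Fix $\epsilon>0$ with $(1+n\epsilon)/q_0<\sigma_0$. For $\rho=1,2,4,\dots$ let $G_\rho$ be the restriction of $G$ to the set
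$$
\rho\le1+\tau<2\rho,\qquad |x-y|\le\rho^{1+\epsilon}.
$$
Then $\|G_\rho\|_{L^{\tilde p}_xL^{p_0}_\tau}\lesssim\rho^{-\sigma_0}$, and $\|G_\rho\|_{L^1_{x,\tau}}$ is bounded by a fixed power of $\rho$. By \eqref{ker}, \eqref{mt} and \eqref{et},
\begin{equation}\label{G1}
\|\Gamma(t)\|_{L^1-L^1}\lesssim\jb{t_+}^{\frac{n-1}2}\jb{t_-}^{-M}.
\end{equation}
By \eqref{causal}, the remainder $G'=G-\sum G_\rho$ satisfies $\|G'(\tau)\|_1\lesssim\jb{\tau}^{-M}$. So \eqref{G1} shows that it contributes $O(\jb{t}^{(n-1)/2})$. If $\rho\ge4\jb{t}$, then $t-\tau\le-\rho/2$ on the support of $G_\rho$, and by \eqref{G1} this piece contributes $O(\rho^{-M})$.

Finally let $\rho<4\jb{t}$, and consider the shell
$$
\Omega=\{x:||x-y|-|t||\le10\rho^{1+\epsilon}\},\qquad |\Omega|\lesssim\rho^{1+n\epsilon}\jb{t}^{n-1}.
$$
Outside $\Omega$ the kernel of $\Gamma(t-\tau)$ is evaluated at distance at least $\rho$ from the light cone. By \eqref{ker} and \eqref{et}, the $L^1$ norm of $(\Gamma*G_\rho)(t)$ there is $O(\rho^{-M}\jb{t}^{(n-1)/2})$. On $\Omega$, H\"older's inequality and \eqref{LSG} give
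$$
\|(\Gamma*G_\rho)(t)\|_{L^1(\Omega)}\lesssim|\Omega|^{\frac1{q_0}}\jb{t}^{\sigma_0}\rho^{-\sigma_0}
\lesssim\jb{t}^{\frac{n-1}2}\rho^{\frac{1+n\epsilon}{q_0}-\sigma_0}.
$$
The sum over $\rho$ converges, which proves the claim.

{\bf Step 5 (Interpolation and summation).} Let $1<p<p_0$. Bilinear complex interpolation between \eqref{T0} and \eqref{T1} gives
\begin{equation}\label{Tp}
\|\mathcal T(\varphi,h)\|_p\lesssim\|\jb{t}^\sigma\varphi\|_p\|h\|_{\bar p}
\end{equation}
for all $\bar p$ in a two-sided neighborhood of $p$.

The weighted norm of $\varphi$ is the quantity which Garrig\'os and Seeger \cite{GaS} showed to be controlled by the multiplier norm. Here this follows from Lemma \ref{lem1}. Indeed, let $f_0$ be the convolution kernel of $F(|D|)$, and form $U(t)$ with the cutoff $\lambda^{2-n}\chi(\lambda)$. In polar coordinates, $U(-t)f_0(0)$ is a constant multiple of $\varphi(t)$. So the case $r=\infty$ of the lemma gives $\|\jb{t}^\sigma\varphi\|_p\lesssim\|f_0\|_p$.

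Now let $F$ be as in the theorem, with $\|F(|D|)\|_{L^p-L^p}\le1$. Put $F_j=F\,\eta(2^{-j}\cdot)$, and under (V1) choose $j_0$ so that $F_j=0$ for $j<j_0$. The kernels of $F_j(2^j|D|)=F(2^j|D|)\eta(|D|)$ are uniformly bounded in $L^p$. After rescaling, \eqref{stone} and \eqref{Tp} therefore show that $\mathcal D_j=(F_j(\sqrt H)-F_j(|D|))Q_j$ satisfies
$$
\|\mathcal D_jh\|_p\lesssim2^{jn(\frac1{\bar p}-\frac1p)}\|h\|_{\bar p},\qquad j\in J.
$$
We use this for one value of $\bar p$ on each side of $p$. Real interpolation of weighted $\ell^\infty(L^p)$ spaces \cite[Theorem 5.6.1]{BL} then yields $\sum_j\|\mathcal D_jh\|_p^p\lesssim\|h\|_p^p$. Since $F_j(\sqrt H)=Q_jF_j(\sqrt H)Q_j$, we have
$$
F(\sqrt H)=\sum_jQ_j\Pi_jF(|D|)Q_j+\sum_jQ_j\mathcal D_j .
$$
The second sum is bounded on $L^p$ by \eqref{LP}. The first is the expectation, over independent random signs $\varepsilon_j,\varepsilon_j'$, of
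$$
\Big(\sum\varepsilon_j\varepsilon_j'Q_j\Big)\Big(\sum\varepsilon_j\Pi_j\Big)F(|D|)\Big(\sum\varepsilon_j'Q_j\Big),
$$
and is bounded as well. This proves \eqref{main}. $\hfill\Box$

\vskip0.2cm
The proof needs \eqref{LS} only at the single exponent $q_0$. When $n=3$ and $s<\frac85$ we may take $q_0=4$, for which \eqref{LS} follows from Bourgain and Demeter \cite{BD}. Thus in this case, as for $n=2$, Theorem \ref{thm1} is independent of \cite{OAI,W}.

\subsection{Applications to Bochner-Riesz means and evolution equations.}

\begin{corollary}\label{cor}
Assume {\rm(V2)} and let $1<p<\infty$.
\begin{itemize}
\item[(i)] $\sup_{E>0}\|S_E^\delta(H)\|_{L^p-L^p}<\infty$ for $\delta>\delta(p)$.
\item[(ii)] $F(H)$ is bounded on $L^p$ if $\sup_{t>0}\|\eta F(t\cdot)\|_{W^{\alpha,2}}<\infty$ for some $\alpha>\delta(p)+\frac12$.
\item[(iii)] $(1+t^2H)^{-\alpha/2}e^{it\sqrt H}$ is bounded on $L^p$, uniformly in $t$, for $\alpha=(n-1)|\frac1p-\frac12|$.
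\item[(iv)] $\|e^{itH}\|_{L^p-L^{p'}}\lesssim|t|^{-n(\frac1p-\frac12)}$ for $0\le\frac1p-\frac12<\frac{n+2}{2n^2}$.
\end{itemize}
Under {\rm(V1)}, assertion {\rm(i)} holds with the supremum taken over $E\ge1$.
\end{corollary}

\begin{proof}
For $V=0$, (i) and (ii) are well known consequences of \eqref{LS}, see \cite{So,LRS}, and (iii) is due to Miyachi \cite{My} and Peral \cite{P}. Theorem \ref{thm1} transfers them to $H$. Assertion (iv) follows from Theorem \ref{thm2} and the free dispersive estimate. Under (V1), take a smooth $\Theta$ equal to $0$ below $\frac14$ and to $1$ above $\frac12$. Theorem \ref{thm1} applies to $\Theta(H)S_E^\delta(H)$, while $(1-\Theta(H))S_E^\delta(H)$ is a Mikhlin multiplier of $H+C$, uniformly for $E\ge1$.
\end{proof}

\section{Counterexamples for short range potentials}\label{sec3}

We construct a potential which scatters a narrow beam into a much wider one. As in \cite{GV,EGG}, it is tuned to the phase of the first Born term. The argument does not use \eqref{LS}.

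\vskip0.2cm
{\bf Proof of Theorem \ref{thm3}.} By duality we may assume $p<2$, and we put $q=p'$.

{\bf Step 1 (Two approximate eigenfunctions).} For large $\ell$ put
$$
L=\ell^{1+\theta},\qquad \alpha=\sqrt L/\ell\le1,\qquad k=1+i/L,\qquad z=k^2,\qquad x_*=3\ell e_1,
$$
and let $\Omega_\ell=\{\ell\le x_1\le2\ell,\ |x'|\le\sqrt L/20\}$. Fix $0\le\psi\in C_0^\infty(B(0,20))$ equal to $1$ on $B(0,10)$, and define
\begin{gather*}
u(x)=e^{ix_1}\psi(x_1/L,x'/\sqrt L),\qquad v(x)=\psi(x/L)v_0(x),\\
v_0(x)=\ell^{\frac{n-1}2}\int_{S^{n-1}}\psi\Big(\frac{100(\omega-e_1)}\alpha\Big)e^{i\bar k(x-x_*)\cdot\omega}\,d\omega .
\end{gather*}
Then $(-\Delta-\bar z)v_0=0$. Suppose $\ell\le|x-x_*|\le23L$. The factor $e^{(x-x_*)\cdot\omega/L}$ is then a smooth amplitude of size one. Stationary phase, with the large parameter $\alpha^2|x-x_*|\ge\ell^\theta$, gives
$$
|v_0(x)|+|\nabla v_0(x)|\lesssim\Big(\frac\ell{|x-x_*|}\Big)^{\frac{n-1}2}\Big(1+\frac{|x'|}{\alpha|x-x_*|}\Big)^{-M}.
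$$
For $x\in\Omega_\ell$ there is exactly one stationary point in the support of the cutoff, and the cutoff equals $1$ near it. Hence $|v|\approx1$ on $\Omega_\ell$, where also $|u|=1$.

Let $f=(-\Delta-z)u$ and $g=(-\Delta-\bar z)v$. The function $g$ is supported in $\{10L\le|x|\le20L\}$. With $N_1=L^{\frac{n+1}{2p}-1}$ and $N_2=L^{-1}(\ell/L)^{\frac{n-1}2}(L^n\alpha^{n-1})^{\frac1q}$, we find
\begin{equation}\label{norms}
L^{-1}\|u\|_p+\|f\|_p\lesssim N_1,\qquad \|g\|_q\lesssim N_2,\qquad N_1N_2=L^{\frac{n-3}2}\ell^{-\theta(n-1)a}.
\end{equation}

{\bf Step 2 (The potential).} Choose $\Omega_\ell'\subset\Omega_\ell$ with $|\Omega_\ell'|\ge|\Omega_\ell|/4$ on which $u\bar v$ takes values in a single quadrant. Let $\ell$ run through a sequence with $\ell_1$ large and $\ell_{i+1}=\ell_i^3$, and put
$$
V=c\sum_\ell\ell^{-\beta}\mathbf 1_{\Omega_\ell'} .
$$
For small $c>0$ this potential has the required size and support. Since $\beta>1$, Agmon's weighted estimate \cite{A} for the free resolvent gives $\|V^{1/2}R_0(z)V^{1/2}\|_{L^2-L^2}\lesssim c$, uniformly in $\ell$. By the Neumann series, $V^{1/2}R_V(z)V^{1/2}$ satisfies the same bound.

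Fix a large term $\ell$ of the sequence. Put $m=\ell^{-\beta}|\Omega_\ell|\approx\ell^{1-\beta}L^{\frac{n-1}2}$, which is a positive power of $\ell$. The later pieces of $V$ do not meet the supports of $u$ and $v$. The earlier pieces have total integral $o(cm)$, and $|u|,|v|\lesssim1$ on their supports. Therefore
$$
|\jb{Vu,v}|\gtrsim cm,\qquad |\jb{VR_V(z)Vu,v}|\lesssim c\,\|V^{1/2}u\|_2\|V^{1/2}v\|_2\lesssim c^2m .
$$
Since $R_0(z)f=u$ and $R_0(\bar z)g=v$, the resolvent identity gives
$$
\jb{R_V(z)f,g}=\jb{u,g}-\jb{Vu,v}+\jb{VR_V(z)Vu,v}.
$$
We now fix $c$ small. By \eqref{norms} we have $|\jb{u,g}|\lesssim LN_1N_2$ and $m\approx L^{1+\delta_0}N_1N_2$. It follows that
\begin{equation}\label{lower}
\|R_V(z)\|_{L^p-L^p}\gtrsim L^{1+\delta_0}
\end{equation}
for all large $\ell$ in the sequence.

{\bf Step 3 (From the resolvent to Bochner-Riesz means).} Suppose that $S_E^\delta(H)$ is bounded on $L^p$ uniformly for $\frac12\le E\le2$, where $0<\delta<\delta_0$; note that $\delta_0<1$. Take $\zeta,\tilde\zeta\in C_0^\infty(\frac12,2)$ with $\zeta=1$ near $1$ and $\tilde\zeta\zeta=\zeta$. Since $V\ge0$, Mikhlin multipliers of $H$ are bounded on $L^p$ \cite{DOS}. So $\tilde\zeta(H)$ and $(1-\zeta(H))R_V(z)$ are bounded uniformly for large $\ell$.

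Let $\Phi(\mu)=\zeta(\mu)/(\mu-z)$. Its Weyl derivative $\Phi^{(1+\delta)}$ vanishes on $[2,\infty)$ and satisfies
$$
\Phi(\mu)=c_\delta\int\Phi^{(1+\delta)}(E)(E-\mu)_+^\delta\,dE,\qquad
\|\Phi^{(1+\delta)}\|_1\lesssim\|\Phi'\|_1^{1-\delta}\|\Phi''\|_1^\delta\lesssim L^{1+\delta}.
$$
Consequently
$$
\zeta(H)R_V(z)=c_\delta\,\tilde\zeta(H)\int_{1/2}^2\Phi^{(1+\delta)}(E)\,E^\delta S_E^\delta(H)\,dE
$$
has norm $O(L^{1+\delta})$ on $L^p$. This contradicts \eqref{lower}. $\hfill\Box$

\begin{thebibliography}{99}

\bibitem{A} S. Agmon, Spectral properties of Schr\"odinger operators and scattering theory, \emph{Ann. Scuola Norm. Sup. Pisa} (4) 2 (1975), 151--218.

\bibitem{B1} M. Beceanu, New estimates for a time-dependent Schr\"odinger equation, \emph{Duke Math. J.} 159 (2011), 417--477.

\bibitem{B2} M. Beceanu, Structure of wave operators for a scaling-critical class of potentials, \emph{Amer. J. Math.} 136 (2014), 255--308.

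\bibitem{BG} M. Beceanu and M. Goldberg, Schr\"odinger dispersive estimates for a scaling-critical class of potentials, \emph{Comm. Math. Phys.} 314 (2012), 471--481.

\bibitem{BL} J. Bergh and J. L\"ofstr\"om, \emph{Interpolation Spaces}, Springer, 1976.

\bibitem{BD} J. Bourgain and C. Demeter, The proof of the $l^2$ decoupling conjecture, \emph{Ann. of Math.} 182 (2015), 351--389.

\bibitem{COSY} P. Chen, E. M. Ouhabaz, A. Sikora and L. Yan, Restriction estimates, sharp spectral multipliers and endpoint estimates for Bochner-Riesz means, \emph{J. Anal. Math.} 129 (2016), 219--283.

\bibitem{DOS} X. T. Duong, E. M. Ouhabaz and A. Sikora, Plancherel-type estimates and sharp spectral multipliers, \emph{J. Funct. Anal.} 196 (2002), 443--485.

\bibitem{EGG} M. B. Erdo\u{g}an, M. Goldberg and W. R. Green, Counterexamples to $L^p$ boundedness of wave operators for classical and higher order Schr\"odinger operators, \emph{J. Funct. Anal.} 285 (2023); arXiv:2206.12929.

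\bibitem{GaS} G. Garrig\'os and A. Seeger, Characterizations of Hankel multipliers, \emph{Math. Ann.} 342 (2008), 31--68.

\bibitem{GS} M. Goldberg and W. Schlag, A limiting absorption principle for the three-dimensional Schr\"odinger equation with $L^p$ potentials, \emph{Int. Math. Res. Not.} (2004), no. 75, 4049--4071.

\bibitem{GV} M. Goldberg and M. Visan, A counterexample to dispersive estimates for Schr\"odinger operators in higher dimensions, \emph{Comm. Math. Phys.} 266 (2006), 211--238.

\bibitem{GWZ} L. Guth, H. Wang and R. Zhang, A sharp square function estimate for the cone in $\R^3$, \emph{Ann. of Math.} 192 (2020), 551--581.

\bibitem{Gu} S. Guti\'errez, Non trivial $L^q$ solutions to the Ginzburg-Landau equation, \emph{Math. Ann.} 328 (2004), 1--25.

\bibitem{HNS} Y. Heo, F. Nazarov and A. Seeger, Radial Fourier multipliers in high dimensions, \emph{Acta Math.} 206 (2011), 55--92.

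\bibitem{HYZ} S. Huang, X. Yao and Q. Zheng, Remarks on $L^p$-limiting absorption principle of Schr\"odinger operators and applications to spectral multiplier theorems, \emph{Forum Math.} 30 (2018); arXiv:1607.02752.

\bibitem{IJ} A. D. Ionescu and D. Jerison, On the absence of positive eigenvalues of Schr\"odinger operators with rough potentials, \emph{Geom. Funct. Anal.} 13 (2003), 1029--1081.

\bibitem{IS} A. D. Ionescu and W. Schlag, Agmon-Kato-Kuroda theorems for a large class of perturbations, \emph{Duke Math. J.} 131 (2006), 397--440.

\bibitem{KRS} C. E. Kenig, A. Ruiz and C. D. Sogge, Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators, \emph{Duke Math. J.} 55 (1987), 329--347.

\bibitem{KST} C. E. Kenig, R. J. Stanton and P. A. Tomas, Divergence of eigenfunction expansions, \emph{J. Funct. Anal.} 46 (1982), 28--44.

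\bibitem{KT} H. Koch and D. Tataru, Carleman estimates and absence of embedded eigenvalues, \emph{Comm. Math. Phys.} 267 (2006), 419--449.

\bibitem{KL} Y. Kwon and S. Lee, Sharp resolvent estimates outside of the uniform boundedness range, \emph{Comm. Math. Phys.} 374 (2020); arXiv:1810.09740.

\bibitem{LRS} S. Lee, K. M. Rogers and A. Seeger, Square functions and maximal operators associated with radial Fourier multipliers, in \emph{Advances in Analysis: The Legacy of Elias M. Stein}, Princeton Univ. Press, 2014; arXiv:1207.6582.

\bibitem{My} A. Miyachi, On some estimates for the wave equation in $L^p$ and $H^p$, \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 27 (1980), 331--354.

\bibitem{Mi} H. Mizutani, Uniform Sobolev estimates for Schr\"odinger operators with scaling-critical potentials and applications, \emph{Anal. PDE} 13 (2020); arXiv:1609.03253.

\bibitem{OAI} OpenAI, Critical local smoothing for the three-dimensional wave equation, preprint (2026), github.com/openai/math.

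\bibitem{P} J. C. Peral, $L^p$ estimates for the wave equation, \emph{J. Funct. Anal.} 36 (1980), 114--145.

\bibitem{SYY} A. Sikora, L. Yan and X. Yao, Spectral multipliers, Bochner-Riesz means and uniform Sobolev inequalities for elliptic operators, \emph{Int. Math. Res. Not.} (2018); arXiv:1506.04883.

\bibitem{Si} B. Simon, Schr\"odinger semigroups, \emph{Bull. Amer. Math. Soc.} 7 (1982), 447--526.

\bibitem{So} C. D. Sogge, Propagation of singularities and maximal functions in the plane, \emph{Invent. Math.} 104 (1991), 349--376.

\bibitem{T} T. Tao, The Bochner-Riesz conjecture implies the restriction conjecture, \emph{Duke Math. J.} 96 (1999), 363--375.

\bibitem{W} X. Wang, OpenAI's proof of the local smoothing conjecture: A harmonic analytic perspective, arXiv:2611.30274.

\bibitem{Y} K. Yajima, The $W^{k,p}$-continuity of wave operators for Schr\"odinger operators, \emph{J. Math. Soc. Japan} 47 (1995), 551--581.

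\end{thebibliography}

\end{document}
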